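# The mean spectral measure and the density of states of Gaussian band matrices of every width

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duy and Shirai computed the mean spectral measure of a random Jacobi matrix with Gaussian diagonal and chi-distributed off-diagonal entries. We extend their theorem to real and complex band matrices of arbitrary width $W$, including the standard Gaussian band matrix and the block tridiagonal GOE and GUE. We obtain exact formulas for the mean spectral measure, the density of states, and all holomorphic moments of the Weyl matrix. We then show that, as $W\to\infty$, the density of states at the spectral edge is given by the tritronquée solution of Painlevé I. This proves a conjecture of Fyodorov and Le Doussal for Gaussian entries, together with its real symmetric analogue.

## 1. Introduction

### 1.1 The model

Let $\mathbb F=\mathbb R$ if $\beta=1$ and $\mathbb F=\mathbb C$ if $\beta=2$. Fix $W\ge1$ and $\theta=(\theta_1,\dots,\theta_W)\in(0,\infty)^W$, and set $\theta_{j+W}=\theta_j$. Let $H=(H_{jk})_{j,k\ge1}$ be self-adjoint, with independent entries on and above the diagonal:

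- $H_{jj}\sim\mathcal N(0,1)$;
- for $0<k-j<W$, $H_{jk}$ has density $\pi^{-\beta/2}e^{-|h|^2}$ on $\mathbb F$;
- $H_{j,j+W}\sim\tilde\chi_{2\theta_j}$, with density $2h^{2\theta_j-1}e^{-h^2}/\Gamma(\theta_j)$ on $(0,\infty)$;
- $H_{jk}=0$ for $k-j>W$.

Let $\bar\mu$ be the mean spectral measure of $(H,e_1)$. Let $\rho$ be the density of states, the limit of the mean eigenvalue distributions of the top left $nW\times nW$ corners. The *Weyl matrix* $G(z)$ is the top left $W\times W$ block of $(H-z)^{-1}$.

The family contains three standard models.

**(a)** For $W=1$ and $\theta_1=\alpha$, $H$ is the matrix $J_\alpha$ of Duy and Shirai [DS].

**(b)** The case $\theta_j\equiv\beta/2$ is the *Gaussian band matrix*: an infinite GOE or GUE matrix with the entries $|j-k|>W$ set to zero. Indeed, a diagonal conjugation removes the phases of its outermost entries.

**(c)** The case $\theta_j=\beta(W+1-j)/2$ is the *block tridiagonal GOE or GUE*, with full Gaussian $W\times W$ off-diagonal blocks $\tilde B_n$. Indeed, put $U_1=I$, use the Bartlett decomposition $U_n\tilde B_n=B_nU_{n+1}$ with $B_n$ lower triangular, and conjugate by $\bigoplus U_n$.

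These conjugations change neither $G$ nor $\rho$.

### 1.2 Previous results

For $W=1$, Duy and Shirai [DS] identified $\bar\mu$ with the associated Hermite measure, which also appears in [ABG]. Spohn [Sp] and Mazzuca [M] showed that $\rho=\partial_\alpha(\alpha\bar\mu)$. Nakano, Trinh and Trinh [NTT] showed that the spectral measure itself is a Dirichlet process. These results use the tridiagonal model of beta ensembles. Rider and Valkó [RV] found solvable finite block analogues of that model, with decreasing Wishart parameters.

For fixed $W\ge2$, the density of states of Gaussian band matrices is known to be smooth [BH] and positive [FZ]. There are also bulk approximations for large $W$; see [DLS] and its references. To my knowledge, no exact formula for $\bar\mu$ or $\rho$ was known for any $W\ge2$.

In the continuum, the Schrödinger operator with matrix white-noise potential was recently solved by Fyodorov and Le Doussal [FL], with extensions in [F, G].

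Sodin [So] proved that band matrices of size $M$ with unimodular entries and $1\ll W\ll M^{5/6}$ have a limiting edge measure on the scale $W^{-4/5}$; see also [LZ]. This measure is described by a series of diagrams. Fyodorov and Le Doussal conjectured that, for complex band matrices, it is the Painlevé I profile of their continuum model.

### 1.3 Exact formulas

Let $\mathcal H$ be the space of self-adjoint $W\times W$ matrices over $\mathbb F$, and let $\Omega\subset\mathcal H$ be the positive definite cone. The tube $\mathcal D=\Omega+i\mathcal H$ is a domain in the complexification of $\mathcal H$. Write $\operatorname{Re}Y=(Y+Y^*)/2$ and $\mathcal D_\eta=\{Y\in\mathcal D:\operatorname{Re}Y\ge\eta\}$.

Let $Y_{[j]}$ be the submatrix of $Y$ with indices $j,\dots,W$, and let $d_j(Y)=\det Y_{[j]}/\det Y_{[j+1]}$, the empty determinant being $1$. On $\mathcal D$ we have $\operatorname{Re}d_j>0$ (see Section 2). Using principal branches, define
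$$\Delta_\theta(Y)=\prod_{j=1}^W d_j(Y)^{-\theta_j-\beta(j-1)/2}.$$

Let $\mathcal T$ be the group of lower triangular matrices over $\mathbb F$ with positive diagonal, with the measure
$$\lambda_\theta(dT)=\prod_j\frac{2T_{jj}^{2\theta_j-1}\,dT_{jj}}{\Gamma(\theta_j)}\prod_{j>k}\frac{dT_{jk}}{\pi^{\beta/2}}.$$
Let $\nu_\theta$ be its image on $\Omega$ under $T\mapsto TT^*$, and put
$$F_\theta(z)=\int_\Omega e^{iz\operatorname{tr}S-\frac12\operatorname{tr}S^2}\,\nu_\theta(dS).$$
This function is entire in $z$ and analytic in $\theta$. For $W=1$ and $\theta_1=a$ it is
$$f_a(z)=\frac1{\Gamma(a)}\int_0^\infty t^{a-1}e^{izt-t^2/2}\,dt.$$
Finally, let $A\in\mathcal H$ have density proportional to $e^{-\operatorname{tr}A^2/2}$.

**Theorem 1.** *The function $F_\theta$ has no zeros in $\{\operatorname{Im}z\ge0\}$. Let $\eta=\operatorname{Im}z>0$, $Y(z)=iG(z)^{-1}$ and $Z=i(A-z)$. For every $\phi$ holomorphic on $\mathcal D$ and bounded on $\mathcal D_\eta$,*
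$$\mathbb E\,\phi(Y(z))=\frac{\mathbb E[\Delta_\theta(Z)\phi(Z)]}{F_\theta(z)}.$$

Thus all holomorphic moments of $G(z)$ are integrals over a single $W\times W$ Gaussian matrix.

**Theorem 2.** *Let $\operatorname{Im}z>0$ and $E\in\mathbb R$.*

*(i) The mean spectral measure is given by*
$$\int\frac{\bar\mu(dx)}{x-z}=i\,\frac{F_{\theta+e_1}(z)}{F_\theta(z)},\qquad \frac{d\bar\mu}{dx}=\frac1\pi\operatorname{Re}\frac{F_{\theta+e_1}(x)}{F_\theta(x)}.$$

*(ii) With $\partial=\sum_j\partial/\partial\theta_j$, the density of states is given by*
$$\int\log\big(i(x-z)\big)\rho(dx)=-\frac{\partial F_\theta(z)}{WF_\theta(z)},\qquad \rho((-\infty,E])=\frac12+\frac1{\pi W}\operatorname{Im}\frac{\partial F_\theta(E)}{F_\theta(E)}.$$
*In particular, $\bar\mu$ and $\rho$ have real-analytic densities.*

*(iii) Let $\beta=2$ and $(a)_k=\Gamma(a+k)/\Gamma(a)$. Then*
$$F_\theta(z)=\frac{\det\big[(\theta_j)_{k-1}\,f_{\theta_j+k-1}(z)\big]_{j,k=1}^W}{\prod_{j<k}(\theta_k-\theta_j)},$$
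*with the limit taken when some $\theta_j$ coincide. For the complex Gaussian band matrix (b),*
$$\rho((-\infty,E])=\frac12+\frac1{\pi W}\operatorname{Im}\frac{\det[I_{jk}]_{j\in\{0,\dots,W-2,W\},\ 0\le k<W}}{\det[I_{jk}]_{0\le j,k<W}},$$
*where $I_{jk}=\int_0^\infty(\log t)^j\,t^k e^{iEt-t^2/2}\,dt$.*

For $W=1$, part (i) is the theorem of [DS]. Integration by parts gives $f_\alpha+izf_{\alpha+1}=(\alpha+1)f_{\alpha+2}$. Hence $m_\alpha=if_{\alpha+1}/f_\alpha$ satisfies $-1/m_\alpha=z+(\alpha+1)m_{\alpha+1}$, the continued fraction of their matrix $A_\alpha$. Their density formula follows from the Wronskian of $f_\alpha$ and $\overline{f_\alpha}$.

Theorem 1 concerns holomorphic statistics at a single $z$. It does not give the full law of the spectral measure, which [NTT] determine for $W=1$.

### 1.4 The edge

We now allow a general variance profile. Let $p$ be a symmetric probability distribution on $\mathbb Z$, with variance $b^2>0$ and characteristic function $\hat p$. Assume that, for a fixed constant $K$,
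$$\operatorname{supp}p\subset[-Kb,Kb],\qquad \max p\le K/b,\qquad \hat p(k)^2\le(1+b^2k^2/K)^{-1}\quad(|k|\le\pi).\tag{P}$$
The uniform distributions on $\{-R,\dots,R\}$, $R\ge1$, satisfy (P) with an absolute constant.

Let $N\ge1$ and $L\in\mathbb N\cup\{\infty\}$. Let $p_L$ be the image of $p$ on $\mathbb Z_L=\mathbb Z/L\mathbb Z$, where $\mathbb Z_\infty=\mathbb Z$. Let $X$ be the centred self-adjoint Gaussian matrix indexed by $\mathbb Z_L\times\{1,\dots,N\}$ with
$$\mathbb E X_{ac}X_{a'c'}=\Sigma_{ac}\big(\delta_{ac'}\delta_{ca'}+\mathbf 1_{\beta=1}\delta_{aa'}\delta_{cc'}\big),\qquad \Sigma_{(x,j),(y,k)}=\frac{p_L(x-y)}N.$$
Let $\rho_X$ be its density of states, that is, its mean spectral measure at any site. Define the effective bandwidth
$$\Lambda=\sqrt3\,Nb.$$
Up to normalisation, model (b) corresponds to $N=1$, $R=W$, $\Lambda=\sqrt{W(W+1)}$. Model (c) corresponds to $N=W$, $R=1$, $\Lambda=\sqrt2\,W$.

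Let $u$ and $v$ be the solutions of
$$u''=6(u^2-x),\qquad u=x^{1/2}+O(|x|^{-2})\ \text{ as }x\to\infty,\ \arg x=2\pi/5,$$
$$2v'=v^2-3u,\qquad v\sim-\sqrt3\,x^{1/4}\ \text{ as }x\to\infty,\ \arg x=4\pi/5.$$
Thus $u$ is Boutroux's tritronquée solution of Painlevé I. Section 6 shows that both functions exist, are unique, and have no real poles.

**Theorem 3.** *Let $g=u$ if $\beta=2$ and $g=u+v'$ if $\beta=1$. Assume (P), $\Lambda\to\infty$ and $NL/\Lambda^{6/5}\to\infty$ (the value $L=\infty$ is allowed). Then for every real $x$,*
$$\Lambda^{6/5}\,\rho_X\big([2+x\Lambda^{-4/5},\infty)\big)\longrightarrow\frac1\pi\int_x^\infty\operatorname{Im}g(y)\,dy.$$

For $\beta=2$, $N=1$ and $R=W$, this reads $\sigma_2'(\xi)=\pi^{-1}\operatorname{Im}u(-\xi)$ in the notation of [FL]. Their transcendent $y_1$ is related to $u$ by $\overline{u(x)}=6^{2/5}y_1(-6^{1/5}x)$ for real $x$. So this is their conjectured formula, including both scaling constants. Non-Gaussian entries are not treated here.

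## 2. Proof of Theorem 1

We use the following elementary facts. If $\operatorname{Re}Y\ge\eta>0$, then $\|Y^{-1}\|\le1/\eta$ and $\operatorname{Re}Y^{-1}>0$. Every Schur complement $Y'$ of $Y$ also has $\operatorname{Re}Y'\ge\eta$, because $x^*Y'x=\xi^*Y\xi$ for a suitable extension $\xi$ of $x$. Consequently,
$$\eta\le\operatorname{Re}d_j(Y)\le|d_j(Y)|\le\|Y\|+\|Y\|^2/\eta\qquad(Y\in\mathcal D_\eta).\tag{1}$$

Cut $H$ into $W\times W$ blocks. It is block tridiagonal with independent blocks. The diagonal blocks $A_n$ are copies of $A$. The blocks $B_n$ above the diagonal are copies of a matrix $B\in\mathcal T$ with law $e^{-\operatorname{tr}BB^*}\lambda_\theta(dB)$.

### 2.1 Two integral identities

For $M\in\mathcal T$ we have the standard triangular Jacobians
$$\lambda_\theta(d(MT))=\prod_jM_{jj}^{2\theta_j+\beta(j-1)}\lambda_\theta(dT),\qquad \lambda_\theta(d(TM))=\prod_jM_{jj}^{2\theta_j+\beta(W-j)}\lambda_\theta(dT),\tag{2}$$
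$$d(M^*M)=2^W\prod_jM_{jj}^{1+\beta(j-1)}dM,\qquad d(MM^*)=2^W\prod_jM_{jj}^{1+\beta(W-j)}dM.\tag{3}$$
Both $M\mapsto M^*M$ and $M\mapsto MM^*$ are bijections from $\mathcal T$ to $\Omega$, and $d_j(M^*M)=M_{jj}^2$.

The first formula in (2) gives Gindikin's integral [FK, Ch. VII]
$$\int e^{-\operatorname{tr}SY}\nu_\theta(dS)=\Delta_\theta(Y)\tag{4}$$
for $Y\in\Omega$, and hence for $Y\in\mathcal D$ by analytic continuation. Since $\mathbb Ee^{-\operatorname{tr}SZ}=e^{iz\operatorname{tr}S-\operatorname{tr}S^2/2}$, it follows that
$$F_\theta(z)=\mathbb E\,\Delta_\theta(Z)\qquad(\operatorname{Im}z>0).\tag{5}$$

The next lemma is the key step. It is related in spirit to the invariance of generalised inverse Gaussian laws under continued fractions with Wishart entries [Be]. Write $Y^U=UYU^*$, and let $dU$ be Haar probability measure on $O(W)$ or $U(W)$, according to $\beta$.

**Lemma 4.** *If $\psi$ is bounded and holomorphic on $\mathcal D$, then for all $Y\in\mathcal D$,*
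$$\int\Delta_\theta(Y^U)\,\mathbb E\psi\big(B(Y^U)^{-1}B^*\big)\,dU=\iint\psi(S)\,e^{-\operatorname{tr}SY^U}\nu_\theta(dS)\,dU.$$

*Proof.* Both sides are holomorphic in $Y$, so it suffices to treat $Y\in\Omega$. There both sides are continuous and invariant under conjugation. It therefore suffices to show that
$$\int_\Omega w(Y)\Delta_\theta(Y)\,\mathbb E\psi(BY^{-1}B^*)\,dY=\int_\Omega w(Y)\int\psi(S)e^{-\operatorname{tr}SY}\nu_\theta(dS)\,dY\tag{6}$$
for every conjugation-invariant $w\in C_c(\Omega)$.

Write $Y=M^*M$ and substitute $B=TM$, so that $BY^{-1}B^*=TT^*$. By (2),
$$\Delta_\theta(Y)\,\mathbb E\psi(BY^{-1}B^*)=\prod_jM_{jj}^{\beta(W-j)-\beta(j-1)}\int\psi(TT^*)\,e^{-\operatorname{tr}(T^*T\,MM^*)}\lambda_\theta(dT).$$
By (3), the prefactor is exactly the Jacobian of the map $Y=M^*M\mapsto\tilde Y=MM^*$. This map preserves eigenvalues, so $w(Y)=w(\tilde Y)$. The left side of (6) therefore equals
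$$\int\psi(TT^*)\int_\Omega w(\tilde Y)\,e^{-\operatorname{tr}(T^*T\tilde Y)}\,d\tilde Y\,\lambda_\theta(dT).$$
The inner integral depends only on the eigenvalues of $T^*T$. Replacing $T^*T$ by $TT^*$ gives (6). ∎

**Lemma 5.** *For $\phi$ as in Theorem 1 and $S\in\Omega$,*
$$\mathbb E\phi(Z+S)\;\mathbb Ee^{-\operatorname{tr}SZ}=\mathbb E\big[\phi(Z)e^{-\operatorname{tr}SZ}\big].$$

*Proof.* The functions
$$e^{-\zeta^2\operatorname{tr}S^2/2}\,\mathbb E\phi(Z+\zeta S)\qquad\text{and}\qquad\mathbb E\big[\phi(Z)e^{-i\zeta\operatorname{tr}SA}\big]$$
are holomorphic for $\operatorname{Re}\zeta>0$ and continuous for $\operatorname{Re}\zeta\ge0$. For $\zeta=iy$ they agree, by the translation $A\mapsto A+yS$. By the reflection principle they agree everywhere. Take $\zeta=1$ and multiply by $e^{iz\operatorname{tr}S}$. ∎

### 2.2 The Riccati recursion

Put $Z_n=i(A_n-z)$ and
$$\Phi_n(Y)=Z_n+B_nY^{-1}B_n^*.$$
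These are i.i.d. holomorphic maps from $\mathcal D$ into $\mathcal D_\eta$. We also set $\Phi_n(\infty)=Z_n$.

**Lemma 6.** *Almost surely $H$ is essentially self-adjoint and $Y(z)\in\mathcal D_\eta$. For every $Y\in\mathcal D\cup\{\infty\}$, we have $\Phi_1\circ\dots\circ\Phi_n(Y)\to Y(z)$ in probability.*

*Proof.* Suppose that $\xi\in\ell^2$, with blocks $\xi_n$, solves $H\xi=\pm i\xi$. Summation by parts gives
$$\sum_{k\le n}\|\xi_k\|^2\le\|B_n\|\,\|\xi_n\|\,\|\xi_{n+1}\|.$$
Almost surely $\liminf\|B_n\|<\infty$, so $\xi=0$. This proves essential self-adjointness.

Let $\Psi=(\Psi_n)_{n\ge1}$ be the first block column of $(i(H-z))^{-1}$, so that $\Psi_1=-iG(z)$. For $x\in\mathbb C^W$,
$$\operatorname{Re}\langle\Psi_1x,x\rangle=\eta\|\Psi x\|^2\ge\eta\|\Psi_1x\|^2.$$
Hence $\Psi_1$ is invertible and $Y(z)=\Psi_1^{-1}\in\mathcal D_\eta$.

Let $K_n$ be the corner of $i(H-z)$ made of $n\times n$ blocks, with $B_nY^{-1}B_n^*$ added to its last diagonal block. Then $\|K_n^{-1}\|\le1/\eta$. By Schur's formula, the first block of $K_n^{-1}$ is $(\Phi_1\circ\dots\circ\Phi_n(Y))^{-1}$.

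The column $(\Psi_1,\dots,\Psi_n)$ solves the equation for the first block column of $K_n^{-1}$, up to an error in the last row equal to
$$B_nY^{-1}B_n^*\Psi_n-iB_n\Psi_{n+1}.$$
Since $\Psi_n\to0$ almost surely and the $B_n$ are identically distributed, this error tends to $0$ in probability. ∎

### 2.3 Conclusion

Define $P\phi(Y)=\mathbb E\phi(\Phi_1(Y))$ and $\mathcal I(\phi)=\mathbb E[\Delta_\theta(Z)\phi(Z)]$. The function $\psi(Y)=\mathbb E\phi(Z+Y)$ is bounded and holomorphic on $\mathcal D$. So is $P\phi(Y)=\mathbb E\psi(BY^{-1}B^*)$.

The law of $Z$ is invariant under conjugation. Lemma 4, Lemma 5 and (4) give, in turn,
$$\mathcal I(P\phi)=\int\psi(S)\,\mathbb Ee^{-\operatorname{tr}SZ}\,\nu_\theta(dS)=\int\mathbb E\big[\phi(Z)e^{-\operatorname{tr}SZ}\big]\nu_\theta(dS)=\mathcal I(\phi).$$
Fubini's theorem applies because $|e^{-\operatorname{tr}SZ}|=e^{-\eta\operatorname{tr}S}$.

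By Lemma 6, $P^n\phi$ converges pointwise and boundedly to the constant $\mathbb E\phi(Y(z))$. By (1), $\Delta_\theta(Z)$ is bounded. Letting $n\to\infty$ in $\mathcal I(\phi)=\mathcal I(P^n\phi)$ and using (5), we obtain
$$\mathcal I(\phi)=F_\theta(z)\,\mathbb E\phi(Y(z)).\tag{7}$$

It remains to exclude zeros of $F_\theta$. For $Q\in\Omega$, apply (7) to $\phi(Y)=e^{-\operatorname{tr}QY}$:
$$\Big|\int e^{iz\operatorname{tr}(S+Q)-\frac12\operatorname{tr}(S+Q)^2}\nu_\theta(dS)\Big|\le|F_\theta(z)|.$$
By continuity this holds for $\operatorname{Im}z\ge0$. If $F_\theta(z)=0$, the nonzero finite complex measure $e^{iz\operatorname{tr}S-\operatorname{tr}S^2/2}\nu_\theta(dS)$ would have vanishing Laplace transform on $\Omega$. This is impossible. ∎

## 3. Proof of Theorem 2

For $t\in[0,\infty)^W$, Theorem 1 and (5) give
$$\mathbb E\prod_jd_j(Y(z))^{-t_j}=\frac{F_{\theta+t}(z)}{F_\theta(z)}.\tag{8}$$

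**(i)** We have $G_{11}=i(Y(z)^{-1})_{11}=i/d_1(Y(z))$. Take $t=e_1$ in (8). The ratio extends analytically across $\mathbb R$, so Stieltjes inversion gives the density.

**(ii)** Put $\log\det Y=\sum_j\log d_j(Y)$ and $Y_{k,n}=\Phi_k\circ\dots\circ\Phi_n(\infty)$. If $H^{(n)}$ is the $nW\times nW$ corner of $H$, then
$$\operatorname{tr}\log\big(i(H^{(n)}-z)\big)=\sum_{k=1}^n\log\det Y_{k,n}.$$
Indeed, the two sides have equal exponentials by Schur's formula, they are continuous in $z$, and their imaginary parts vanish as $z\to i\infty$.

The matrix $Y_{k,n}$ has the law of $Y_{1,n-k+1}$. Also $\|Y_{1,n}\|\le\|Z_1\|+\|B_1\|^2/\eta$. By (1), Lemma 6 and dominated convergence, $\mathbb E\log\det Y_{1,n}\to\mathbb E\log\det Y(z)$. The mean eigenvalue distributions of $H^{(n)}$ have bounded second moments. Taking expectations and dividing by $nW$ therefore gives
$$\int\log\big(i(x-z)\big)\rho(dx)=\frac1W\,\mathbb E\log\det Y(z).$$
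Differentiating (8) at $t=0$ in the direction $(1,\dots,1)$ proves the first formula.

As $z\to E+i0$, the imaginary part of the integrand converges boundedly to $\frac\pi2\operatorname{sgn}(x-E)$. The limit of the right side is continuous in $E$. Hence $\rho$ has no atoms, and the second formula follows.

**(iii)** Let $l_j(S)$ be the ratio of the $j$th and $(j-1)$st leading principal minors of $S$, so that $l_j(TT^*)=T_{jj}^2$. By (3), for $\beta=2$,
$$\nu_\theta(dS)=c\prod_j\frac{l_j(S)^{\theta_j-1-(W-j)}}{\Gamma(\theta_j)}\,dS.$$
In this proof $c$ denotes nonzero constants depending only on $W$. Let $V(t)=\prod_{j<k}(t_k-t_j)$. The Gelfand–Naimark formula [GN] states that, if $S\in\Omega$ has eigenvalues $t_1,\dots,t_W$,
$$\int_{U(W)}\prod_jl_j(S^U)^{a_j-(W-j)}\,dU=c\,\frac{\det[t_k^{a_j}]}{V(a)V(t)}.$$
Weyl's integration formula and Andréief's identity now give
$$F_\theta(z)=\frac{c}{V(\theta)\prod_j\Gamma(\theta_j)}\det\Big[\int_0^\infty t^{\theta_j+k-2}e^{izt-t^2/2}dt\Big]_{j,k=1}^W.$$
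This is the stated formula up to the factor $c$. As $y\to\infty$, (5) gives $F_\theta(iy)\sim y^{-\sum_j(\theta_j+j-1)}$ and $f_a(iy)\sim y^{-a}$. Since $\det[(\theta_j)_{k-1}]=V(\theta)$, the factor equals $1$.

Letting all $\theta_j\to a$ gives
$$F_{(a,\dots,a)}(z)=\frac c{\Gamma(a)^{W}}\det\Big[\int_0^\infty(\log t)^j\,t^{a-1+k}e^{izt-t^2/2}dt\Big]_{j,k=0}^{W-1}.$$
The $a$-derivative of row $j$ is row $j+1$, so only the last row contributes to the derivative of the determinant. The factor $\Gamma(a)^{-W}$ has a real logarithmic derivative. Apply (ii) at $a=1$. ∎

## 4. The block model and the enumeration of maps

A *map* is a connected graph cellularly embedded in a closed surface. For $\beta=2$ we allow only orientable surfaces, and for $\beta=1$ all surfaces. A map with $n$ edges, $\mathsf V$ vertices and $\mathsf F$ faces has Euler genus $h=2-\mathsf V+n-\mathsf F$. Let $Q_h(n)$ be the number of rooted maps with $n$ edges and Euler genus $h$. We use three known results.

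**(M1)** ([BIZ] for $\beta=2$; [GJ] for $\beta=1$.) As formal power series in $\varepsilon$,
$$\log\mathbb E\det(1-\varepsilon A)^{-\alpha}=\sum_{n\ge1}\frac{\varepsilon^{2n}}{2n}\Big(\frac\beta2\Big)^{n+1}\sum_{\substack{\text{rooted maps}\\ \text{with }n\text{ edges}}}\Big(\frac{2\alpha}\beta\Big)^{\mathsf V}W^{\mathsf F}.$$

**(M2)** ([BC].) For fixed $h$, $12^{-n}n^{-5(h-2)/4}Q_h(n)\to\tau_h$. Here $\tau_h=\mathsf t_{h/2}$ for $\beta=2$, and $\tau_h=\mathsf t_{h/2}+\mathsf p_{h/2}$ for $\beta=1$. The numbers $\mathsf t_k$ and $\mathsf p_k$ are the orientable and non-orientable map constants, with $\mathsf t_k=0$ for $k\notin\mathbb Z$ and $\mathsf p_0=0$.

**(M3)** ([BGR, GLM] for $\hat u$; conjectured in [GM] and proved in [Ca, Theorem 1.1] for $\hat v$.) Define the formal series
$$\hat u=-\sum_{k\ge0}2^{k-2}\,\Gamma\!\big(\tfrac{5k-1}2\big)\,\mathsf t_k\,x^{\frac{1-5k}2},\qquad \hat v=\sum_{k\ge0}2^{\frac{k-3}2}\,\Gamma\!\big(\tfrac{5k-1}4\big)\,\mathsf p_{\frac{k+1}2}\,x^{\frac{1-5k}4}.$$
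They begin with $x^{1/2}$ and $-\sqrt3\,x^{1/4}$. They satisfy $\hat u''=6(\hat u^2-x)$ and $2\hat v'=\hat v^2-3\hat u$.

**Proposition 7.** *In model (c), for $n\ge1$,*
$$\int x^{2n}\rho(dx)=\Big(\frac{\beta W}2\Big)^n\sum_h\frac{n+2-h}2\,Q_h(n)\,W^{-h}.$$

*Proof.* In model (c), all exponents in $\Delta_\theta$ equal $-\beta W/2$. Put $z=iy$ and $\varepsilon=1/z$. Theorem 2(ii) and (5) give
$$\int\log(1-\varepsilon x)\rho(dx)=-\frac1W\,\partial_\alpha\log\mathbb E\det(1-\varepsilon A)^{-\alpha}\Big|_{\alpha=\beta W/2}.$$
For imaginary $\varepsilon$ and real $x$ we have $|1-\varepsilon x|\ge1$, and all moments are finite. So both sides are smooth at $\varepsilon=0$ along the imaginary axis, and we may differentiate under the integrals.

Comparing Taylor coefficients using (M1) gives $\int x^{2n}d\rho=(\beta/2)^n\sum\mathsf V\,W^{\mathsf V+\mathsf F-2}$. Duality exchanges $\mathsf V$ and $\mathsf F$, so we may replace $\mathsf V$ by $(\mathsf V+\mathsf F)/2=(n+2-h)/2$. ∎

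Through Wick's formula, Proposition 7 is also the counting identity given by the bijections between labelled one-face maps and quadrangulations [CMS, CD]. Chapuy [Ch] noted the resulting link between labelled one-face maps and the formal Painlevé I series.

## 5. High moments for a general profile

Wick's formula expresses $m_n=\int x^{2n}\rho_X(dx)$ as a sum over pairwise gluings of the sides of a labelled $2n$-gon. For $\beta=2$ only orientable gluings occur. Each gluing is a one-face map. Its weight is the sum of $\prod_{\text{edges}}\Sigma$ over all assignments of sites to its vertices, with one vertex pinned.

Write $m_n=\sum_{h=0}^nm_{n,h}$ according to Euler genus. Since $\Sigma$ is stochastic, $m_{n,0}$ is the $n$th Catalan number. In this section $C$ denotes constants depending only on $K$.

**Proposition 8.** *Assume (P), and put $M_{n,h}=4^{-n}\Lambda^hn^{(6-5h)/4}m_{n,h}$.*

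*(i) If $L\ge bn^{1/4}$ and $h\ge1$, then $M_{n,h}\le C^hh^{-h/4}$.*

*(ii) If $n\to\infty$ and $L/(bn^{1/4})\to\infty$, then $M_{n,h}\to2^{h/2-1}\tau_h$ for each fixed $h$.*

*Proof.* We use the scheme decomposition of [CMS], which parallels the diagram method of [So].

*Step 1: reduction to schemes.* Let $h\ge1$. Repeatedly deleting leaves does not change the weight, and it leaves the *core* of the map.

Consider gluings whose core has $\ell$ edges. A fraction $\ell/n$ of the rotations of such a gluing have their first side in the core. A gluing with this property consists of a leafless gluing and a plane tree in each of its $2\ell$ corners. There are $\frac\ell n\binom{2n}{n-\ell}$ such forests with $n-\ell$ edges. Hence each leafless gluing with $\ell$ edges is counted with multiplicity $\binom{2n}{n-\ell}$.

For $h\ge2$, erase the vertices of degree two in the core. This gives a *scheme* $\mathfrak s$, a gluing with all degrees at least three. Its $r$ edges carry lengths $\ell_e\ge1$, with sum $|\ell|$. Euler's formula gives $r\le3h-3$. A fraction $r/|\ell|$ of the rotations of the core start at a vertex of the scheme. Therefore
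$$m_{n,h}=\sum_{\mathfrak s}\sum_{\ell\in\mathbb N^r}\frac{|\ell|}r\binom{2n}{n-|\ell|}w(\mathfrak s,\ell),\qquad w(\mathfrak s,\ell)=N^{-h}\sum_x\prod_{e=\{a,c\}}p_L^{*\ell_e}(x_a-x_c).\tag{9}$$
Here $x$ assigns points of $\mathbb Z_L$ to the vertices of $\mathfrak s$, with one vertex pinned at $0$.

There are at most $(Ch)^h$ schemes of Euler genus $h$. To see this, let $\epsilon_h(r)$ count all gluings of a $2r$-gon of Euler genus $h$. Apply Wick's formula to the $r\times r$ GOE or GUE matrix $X_r$ with $\Sigma\equiv1/r$. The standard Gaussian norm bound gives
$$\sum_h\epsilon_h(r)r^{-h}\le\mathbb E\|X_r\|^{2r}\le C^r.$$
Hence $\epsilon_h(r)\le C^rr^h$, and we sum over $r\le3h$.

*Step 2: the upper bound.* For $\ell\ge2$, (P) and Bernoulli's inequality give
$$|\hat p(k)|^\ell\le\big(1+\ell b^2k^2/(2K)\big)^{-1}\qquad(|k|\le\pi).\tag{10}$$
Fourier inversion yields $\max p_L^{*\ell}\le C(b^{-1}\ell^{-1/2}+L^{-1})$. For $\ell=1$ the same bound follows directly from (P) and $L\ge b$.

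Fix a spanning tree $\mathfrak t$ of $\mathfrak s$. It omits exactly $h$ edges. Bound their factors by their maxima and sum over $x$ along the tree:
$$w(\mathfrak s,\ell)\le(C/\Lambda)^h\prod_{e\notin\mathfrak t}\big(\ell_e^{-1/2}+n^{-1/4}\big).\tag{11}$$
With $y=|\ell|/\sqrt n$ we also have
$$4^{-n}|\ell|\binom{2n}{n-|\ell|}\le ye^{-y^2/2}\le e^{-y^2/4}\le e^{h-\sqrt h\,y}.\tag{12}$$

The sum over $\ell$ now factorises. Put $\delta=\sqrt{h/n}$, which is at most $1$ because $m_{n,h}=0$ for $h>n$. Each tree edge contributes $\sum_{j\ge1}e^{-\delta j}\le\delta^{-1}$. Each other edge contributes $\sum_{j\ge1}(j^{-1/2}+n^{-1/4})e^{-\delta j}\le3\delta^{-1/2}$. Thus a scheme with $r$ edges contributes at most
$$(C/\Lambda)^h(n/h)^{r/2-h/4}\tag{13}$$
to $4^{-n}m_{n,h}$. Since $r/2-h/4\le(5h-6)/4$, multiplying by $(Ch)^h$ proves (i) for $h\ge2$.

*Step 3: the limit does not depend on the profile.* Fix $h\ge2$. By (13), only schemes with $r=3h-3$ contribute to the limit of $M_{n,h}$. Fourier expansion on the edges outside $\mathfrak t$ gives
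$$w(\mathfrak s,\ell)=N^{-h}\int_{(-\pi,\pi]^h}\prod_e\hat p(k_e)^{\ell_e}\prod_{e\notin\mathfrak t}\frac{dk_e}{2\pi}.$$
For $e\in\mathfrak t$, $k_e$ is a fixed integer combination of the integration variables. For finite $L$, $dk/2\pi$ means the uniform probability measure on $\frac{2\pi}L\mathbb Z\cap(-\pi,\pi]$.

Put $\ell_e=\lceil y_e\sqrt n\rceil$ with $y_e>0$, and $k_e=q_e/(bn^{1/4})$. By (P), $\hat p(k_e)=1-q_e^2/(2\sqrt n)+O(q_e^4/n)$. The range of $q$ expands to $\mathbb R^h$ because $b\ge1/K$. For finite $L$, the mesh $2\pi bn^{1/4}/L$ tends to zero. Using (10) as a majorant on the edges outside $\mathfrak t$, we obtain
$$(Nbn^{1/4})^h\,w(\mathfrak s,\ell)\longrightarrow w_{\mathfrak s}(y):=\int_{\mathbb R^h}e^{-\frac12\sum_ey_eq_e^2}\frac{dq}{(2\pi)^h}.$$

The left side of (12) tends to $\pi^{-1/2}|y|e^{-|y|^2}$, where $|y|=\sum_ey_e$. The bounds (11) and (12) provide an integrable majorant in $y$. Hence
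$$M_{n,h}\longrightarrow c_h:=\frac{3^{h/2}}{(3h-3)\sqrt\pi}\sum_{\mathfrak s:\,r=3h-3}\int_{\mathbb R_+^r}|y|e^{-|y|^2}w_{\mathfrak s}(y)\,dy.$$
This constant depends only on $h$ and $\beta$.

*Step 4: the cases $h=0,1$.* The Catalan asymptotics give $M_{n,0}\to c_0=\pi^{-1/2}$. The case $h=1$ occurs only for $\beta=1$. The core is then a cycle, and there is one leafless gluing of each length. So
$$m_{n,1}=N^{-1}\sum_{\ell\ge1}\binom{2n}{n-\ell}p_L^{*\ell}(0).$$
The estimates of Steps 2 and 3, for a single loop, give $M_{n,1}\le C$ and
$$M_{n,1}\to c_1=\sqrt{3/\pi}\int_0^\infty e^{-y^2}(2\pi y)^{-1/2}dy.$$

*Step 5: the value of $c_h$.* Take $L=\infty$ and $p$ uniform on $\{-1,0,1\}$. This is model (c) with $W=N$, divided by $\sqrt{3\beta N/2}$. The quantity $N^hm_{n,h}$ does not depend on $N$. Comparing powers of $N$ in Proposition 7 gives
$$m_{n,h}=3^{-n}\,\frac{n+2-h}2\,Q_h(n)\,N^{-h}.$$
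Since $\Lambda=\sqrt2\,N$, (M2) gives $c_h=2^{h/2-1}\tau_h$. ∎

## 6. Proof of Theorem 3

### 6.1 The limiting measure

Let $\sigma_\Lambda$ be the image of $\Lambda^{6/5}\rho_X|_{(0,\infty)}$ under $\lambda\mapsto2\Lambda^{4/5}\log(\lambda/2)$. Put $\mathcal L_\Lambda(t)=\int e^{tx}\sigma_\Lambda(dx)$. Since $\rho_X$ is symmetric,
$$\mathcal L_\Lambda(n\Lambda^{-4/5})=\tfrac12\Lambda^{6/5}4^{-n}m_n.$$
If $n\Lambda^{-4/5}\to t>0$, then $L/(bn^{1/4})\to\infty$, because $NL/\Lambda^{6/5}\to\infty$. By Proposition 8, the last display then converges to
$$\mathcal L(t)=\sum_{h\ge0}2^{h/2-2}\tau_h\,t^{(5h-6)/4},$$
and this series converges absolutely for all $t>0$.

The functions $\mathcal L_\Lambda$ are holomorphic for $\operatorname{Re}t>0$. By convexity on the real axis they are locally uniformly bounded, hence equicontinuous. So $\mathcal L_\Lambda(t)\to\mathcal L(t)$ for every $t>0$.

Apply the continuity theorem for moment generating functions to $e^x\sigma_\Lambda(dx)$. It gives a positive measure $\sigma$ with
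$$\int e^{tx}\sigma(dx)=\mathcal L(t)\qquad(\operatorname{Re}t>0),$$
and $e^x\sigma_\Lambda\to e^x\sigma$ weakly. Since $2\Lambda^{4/5}\log(1+x\Lambda^{-4/5}/2)\to x$, it remains to show that $\sigma(dx)=\pi^{-1}\operatorname{Im}g(x)\,dx$.

The measure $\sigma$ is tempered, because $\sigma([-s,\infty))\le e\,\mathcal L(1/s)=O(s^{3/2})$ as $s\to\infty$.

Let $\hat g=\hat u$ for $\beta=2$ and $\hat g=\hat u+\hat v'$ for $\beta=1$. Write $\hat g=\sum_hg_hx^{-a_h}$ with $a_h=(5h-2)/4$. The definitions in (M3) say exactly that
$$\mathcal L(t)=-\sum_hg_h\frac{t^{a_h-1}}{\Gamma(a_h)}.\tag{14}$$

### 6.2 Summing the formal series

For $a\in\mathbb R$, let $k_a(y)=e^{-i\pi a/2}y_+^{a-1}/\Gamma(a)$. For $a\le0$ this is the usual distribution defined by analytic continuation in $a$. These distributions are supported in $[0,\infty)$ and satisfy
$$k_a*k_{a'}=k_{a+a'},\qquad iy\,k_a=-a\,k_{a+1},\qquad\langle k_a,e^{ixy}\rangle=x^{-a}\quad(\operatorname{Im}x>0).$$

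Consider a formal series $\hat f=\sum\gamma_jx^{-s_j}$, with $s_j\in\frac14\mathbb Z$ increasing, such that $\sum\gamma_jy^{s_j-1}/\Gamma(s_j)$ converges absolutely for all $y>0$. Define $\mathcal B\hat f=\sum\gamma_jk_{s_j}$. Apart from finitely many terms, this is a locally uniformly convergent series of continuous functions. The map $\mathcal B$ turns products into convolutions and $d/dx$ into multiplication by $iy$.

If $\mathcal B\hat f$ is tempered, we call $\hat f$ *summable*. Its sum is the holomorphic function
$$f(x)=\langle\mathcal B\hat f,e^{ixy}\rangle,\qquad\operatorname{Im}x>0.$$
Tempered distributions supported in $[0,\infty)$ form a convolution algebra, on which this transform is multiplicative. Summation therefore respects products and derivatives.

Moreover, $f$ has the asymptotic expansion $\hat f$ along every ray $0<\arg x<\pi$. To see this, subtract finitely many terms and split the remainder with a smooth cutoff. Watson's lemma handles the part near $y=0$. A tempered distribution supported in $[1,\infty)$ contributes $O(|x|^me^{-\operatorname{Im}x/2})$ for some $m$.

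For $a>0$ we have, in the sense of distributions,
$$\lim_{\varepsilon\downarrow0}\frac{(\varepsilon-iy)^{a-1}}{\Gamma(a)}=ik_a(y)+\overline{ik_a(-y)}.$$
Differentiating the case $a=\frac12$ gives the same identity for $a=a_0=-\frac12$. By (14), the Fourier transform of $\sigma$ is therefore
$$\int e^{-ixy}\sigma(dx)=\lim_{\varepsilon\downarrow0}\mathcal L(\varepsilon-iy)=-i\mathcal B\hat g(y)+\overline{-i\mathcal B\hat g(-y)}.$$
On $(0,\infty)$, $\mathcal B\hat g$ thus agrees with a tempered distribution. Hence $\hat g$ is summable. Denoting its sum by $g$, Fourier inversion gives
$$\sigma=\frac1\pi\operatorname{Im}g(x+i0)\quad\text{as distributions.}\tag{15}$$

### 6.3 Identification of the sums

The case $\beta=2$ shows that $\hat u$ is summable. The case $\beta=1$ then shows that $\mathcal B\hat v'=iy\,\mathcal B\hat v$ is tempered, so $\hat v$ is summable too. By (M3) and Section 6.2, the sums $u$ and $v$ are holomorphic in the upper half-plane. They satisfy the equations and the asymptotic conditions of Section 1.4.

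*Uniqueness of $u$.* On the ray $x=se^{2\pi i/5}$, the difference $d$ of two solutions with the prescribed asymptotics satisfies
$$d_{ss}=\big(-12s^{1/2}+O(s^{-2})\big)d.$$
By the Liouville–Green theorem, a nonzero solution has the form
$$d=s^{-1/8}\big(c_+e^{i\omega}+c_-e^{-i\omega}+o(1)\big),\qquad\omega=\tfrac{8\sqrt3}5s^{5/4},$$
with $(c_+,c_-)\ne0$. This is incompatible with $d=O(s^{-2})$, so $d=0$.

*Uniqueness of $v$.* On the ray $x=se^{4\pi i/5}$, the difference of two solutions with the prescribed asymptotics satisfies $d_s=(\sqrt3+o(1))s^{1/4}d$. A nonzero solution grows faster than any power of $s$, so again $d=0$.

*Absence of real poles.* By the Painlevé property, $u$ extends meromorphically to $\mathbb C$, with principal part $(x-x_0)^{-2}$ at each pole $x_0$. For real $x_0$ we have $\operatorname{Im}(x-x_0+i0)^{-2}=\pi\delta'_{x_0}$, which is not a measure. By (15) with $\beta=2$, $u$ has no real pole.

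Next write $v=-2\chi'/\chi$, where $\chi''=\frac34u\chi$. The function $\chi$ continues holomorphically across $\mathbb R$. At a real zero $x_0$ of $\chi$, the function $u+v'$ would have principal part $2(x-x_0)^{-2}$. This contradicts (15) with $\beta=1$.

Thus $g$ is analytic on $\mathbb R$, and (15) reads $\sigma(dx)=\pi^{-1}\operatorname{Im}g(x)\,dx$. This proves Theorem 3. ∎

## References

- [ABG] R. Allez, J.-P. Bouchaud, A. Guionnet, *Invariant beta ensembles and the Gauss–Wigner crossover*, Phys. Rev. Lett. 109 (2012).
- [BC] E. A. Bender, E. R. Canfield, *The asymptotic number of rooted maps on a surface*, J. Combin. Theory A 43 (1986).
- [Be] E. Bernadac, *Random continued fractions and inverse Gaussian distribution on a symmetric cone*, J. Theoret. Probab. 8 (1995).
- [BGR] E. A. Bender, Z. Gao, L. B. Richmond, *The map asymptotics constant $t_g$*, Electron. J. Combin. 15 (2008).
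- [BH] B. Brodie, P. D. Hislop, *The density of states and local eigenvalue statistics for random band matrices of fixed width*, arXiv:2008.13167.
- [BIZ] D. Bessis, C. Itzykson, J.-B. Zuber, *Quantum field theory techniques in graphical enumeration*, Adv. Appl. Math. 1 (1980).
- [Ca] S. R. Carrell, *The non-orientable map asymptotics constant $p_g$*, arXiv:1406.1760.
- [CD] G. Chapuy, M. Dołęga, *A bijection for rooted maps on general surfaces*, J. Combin. Theory A 145 (2017).
- [Ch] G. Chapuy, *The structure of unicellular maps, and a connection between maps of positive genus and planar labelled trees*, arXiv:0804.0546.
- [CMS] G. Chapuy, M. Marcus, G. Schaeffer, *A bijection for rooted maps on orientable surfaces*, SIAM J. Discrete Math. 23 (2009).
- [DLS] M. Disertori, M. Lohmann, S. Sodin, *The density of states of 1D random band matrices via a supersymmetric transfer operator*, arXiv:1810.13150.
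- [DS] T. K. Duy, T. Shirai, *The mean spectral measures of random Jacobi matrices related to Gaussian beta ensembles*, arXiv:1504.06904.
- [F] Y. V. Fyodorov, *The $N$-channel white-noise Schrödinger operator in all three Dyson classes. I*, arXiv:2611.21067.
- [FK] J. Faraut, A. Korányi, *Analysis on Symmetric Cones*, Oxford, 1994.
- [FL] Y. V. Fyodorov, P. Le Doussal, *Exact spectral integrability of a finite-channel random Schrödinger operator*, arXiv:2610.27154.
- [FZ] J. Fan, G. Zou, *Poisson statistics of one-dimensional random band matrices*, arXiv:2609.23389.
- [G] A. Grabsch, *Exact Lyapunov spectrum and localization length of the multichannel disordered Schrödinger equation*, arXiv:2611.34455.
- [GJ] I. P. Goulden, D. M. Jackson, *Maps in locally orientable surfaces and integrals over real symmetric surfaces*, Canad. J. Math. 49 (1997).
- [GLM] S. Garoufalidis, T. T. Q. Lê, M. Mariño, *Analyticity of the free energy of a closed 3-manifold*, SIGMA 4 (2008).
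- [GM] S. Garoufalidis, M. Mariño, *Universality and asymptotics of graph counting problems in non-orientable surfaces*, J. Combin. Theory A 117 (2010).
- [GN] I. M. Gelfand, M. A. Naimark, *Unitäre Darstellungen der klassischen Gruppen*, Akademie-Verlag, 1957.
- [LZ] D.-Z. Liu, G. Zou, *Edge statistics for random band matrices*, arXiv:2401.00492.
- [M] G. Mazzuca, *On the mean density of states of some matrices related to the beta ensembles and an application to the Toda lattice*, arXiv:2008.04604.
- [NTT] F. Nakano, H. D. Trinh, K. D. Trinh, *The spectral measures of random Jacobi matrices related to beta ensembles at high temperature and Dirichlet processes*, arXiv:2601.13674.
- [RV] B. Rider, B. Valkó, *Solvable families of random block tridiagonal matrices*, arXiv:2412.04579.
- [So] S. Sodin, *The spectral edge of some random band matrices*, Ann. of Math. 172 (2010).
- [Sp] H. Spohn, *Generalized Gibbs ensembles of the classical Toda chain*, J. Stat. Phys. 180 (2020).
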